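# Continuation of $J$-holomorphic curves past singular cycles, and the symplectic isotopy problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(J_t)$ be a generic path of tame almost complex structures on a closed symplectic $4$-manifold, such that $c_1$ is positive on all $J_t$-curves. We show that a smooth or nodal curve can be continued along the whole path, whatever the singularities and multiplicities of the cycles to which it may degenerate. As an application, every symplectic surface in $\mathbf{CP}^2$, of any degree, embedded or with positive nodes, is symplectically isotopic to an algebraic curve. For embedded connected surfaces on which $c_1$ is positive, the same holds in every del Pezzo surface.

AMS 53D35, 32Q65, 57K43

## 1. Introduction and statement of the results

The study of symplectic surfaces by deforming an almost complex structure goes back to M. Gromov [G]. A symplectic surface $S$ in a closed symplectic $4$-manifold $(V,\omega)$ is holomorphic for some tame structure $J_1$. One joins $J_1$ to an integrable structure $J_0$ and tries to carry $S$ along. If $c_1\cdot S>0$ there is no local obstruction ([G], [HLS]), and the whole difficulty is that the curve may degenerate.

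The gluing theorem of J.-C. Sikorav [Sik] shows that a degeneration can be bypassed when the limit is reduced, has only ordinary double points, and has $c_1>0$ on each component. He deduced that symplectic surfaces of degree $3$ in $\mathbf{CP}^2$ are isotopic to algebraic curves, and asked whether this holds in every degree. V. Shevchishin [Sh1] reached degree $6$. The best previous result known to us is due to B. Siebert and G. Tian [ST], who were able to treat certain limits with multiple components.

**Theorem 0.** *A symplectic surface of degree at most $17$ in $\mathbf{CP}^2$ is symplectically isotopic to an algebraic curve.*

They also treated connected surfaces of degree at most $7$ over the base in $S^2$-bundles over $S^2$. For irreducible nodal surfaces in $\mathbf{CP}^2$, the isotopy property is known in genus $0$ [B] and in genus at most $4$ [Sh2].

We shall remove all these bounds. We do not describe the neighbourhood of a singular curve. Instead we prove the consequence of gluing which is needed for isotopy, and we prove it for arbitrary singularities and multiplicities.

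Let $(J_t)$ be a smooth path of $\omega$-tame structures, defined on the closure of a bounded open interval $I$, and fix $A\in H_2(V;\mathbf Z)$. Let $\mathcal Z$ be the space of pairs $x=(t,C)$, where $t\in I$ and $C=\sum m_aC_a$ is a *$J_t$-cycle* in the class $A$. This means that the $C_a$ are distinct irreducible $J_t$-curves and the $m_a$ are positive integers. If $g_a$ is the geometric genus of $C_a$, we set
$$n(C_a)=c_1\cdot C_a+g_a-1,\qquad n(x)=\sum_a n(C_a),\qquad \mathcal Z_r=\{x\in\mathcal Z\mid n(x)=r\}.$$
Note that the multiplicities do not enter in $n(x)$. Our first assumption is

**(P)** *$c_1\cdot C_a>0$ for every component of every cycle in $\mathcal Z$.*

We call $x$ *nodal* if the support $|C|$ is immersed and its only singularities, if any, are transverse double points. Under (P), the nodal elements of $\mathcal Z_r$ form a manifold $\mathcal Z_r^{\rm nod}$ of dimension $2r+1$.

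We say that $x=(t,C)$ has a *holomorphic crossing* if $|C|$ has at least two local branches at some point $p$, and if on a neighbourhood of $(t,p)$ in $I\times V$ the structure is integrable and independent of the parameter.

**Theorem 1.** *Assume (P), and let $\mathcal S$ be a connected component of one of the manifolds $\mathcal Z_r^{\rm nod}$. Let $\mathcal B\subset\mathcal Z$ be the set of cycles which are not nodal. If the members of $\mathcal S$ have embedded support, remove from $\mathcal B$ the cycles with a holomorphic crossing. Assume that*

**(G)** *for every $r$, the set $\mathcal B\cap\mathcal Z_r$ has dimension at most $2r-1$.*

*Then the projection $t:\mathcal S\to I$ is onto.*

Dimension is understood in the sense of 2.1. Condition (G) holds for a generic path. Holomorphic crossings serve only to reach an integrable structure which is not generic, and they are not needed for $\mathbf{CP}^2$.

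A *nodal symplectic surface* is a closed, possibly disconnected, symplectically immersed surface whose only multiple points are transverse positive double points. Isotopies of such surfaces are taken among nodal symplectic surfaces.

**Theorem 2.** *Every embedded or nodal symplectic surface in $(\mathbf{CP}^2,\omega_{FS})$ is symplectically isotopic to an algebraic curve. In particular, any two embedded symplectic surfaces of the same degree are symplectically isotopic.*

By Harris' irreducibility theorem [Ha], it follows that irreducible nodal symplectic surfaces in $\mathbf{CP}^2$ are classified by degree and genus.

**Theorem 3.** *Let $(V,J_0)$ be a del Pezzo surface and $\omega$ a symplectic form taming $J_0$. Every connected embedded symplectic surface $S$ with $c_1\cdot S>0$ is symplectically isotopic to a smooth complex curve. Any two homologous such surfaces are symplectically isotopic.*

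This includes both $S^2$-bundles over $S^2$. The condition $c_1\cdot S>0$ is necessary, and it is automatic if $[\omega]$ is proportional to $c_1$.

The proof of Theorem 1 is variational. To each cycle $x$ we attach a "conormal space" $N_x$, which never contains $dt$. We then show that if a function has a local minimum on $\overline{\mathcal S}$ at $x$, its differential lies in $N_x$. The main estimate is a uniform bound for the adjoint of the normal $\overline\partial$-operator. This adjoint acts on a line bundle of negative degree, and negativity survives both cusps and multiple covers.

Several ideas are borrowed. Induction over strata of constant genus is used in [Ha], [Sh2] and [ST]. The vanishing argument is that of [G] and [HLS], and $(2,0)$-forms along $J$-curves are exploited in [LP]. Paragraphs 3.3 and 4.1 are modelled on Whitney's conditions (a) and (b) [Wh]. Testing a closed set by functions with a local extremum is Bony's device [Bo].

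**Organization of the paper.** Section 2 describes the space of cycles. In section 3 we define the conormal spaces and show that they are stable under limits. In section 4 we construct two barrier functions, which take the place of gluing. Theorem 1 is proved in section 5, and Theorems 2 and 3 in section 6. Condition (P) is assumed throughout sections 2 to 5.

## 2. The space of $J$-cycles

We use freely the basic properties of $J$-curves in dimension $4$ ([MS], Chapter 2 and Appendix E). These include the similarity principle and the adjunction inequality $C\cdot C\ge 2g-2+c_1\cdot C$ for an irreducible curve.

### 2.1. Definition of the topology

For $x=(t,\sum m_aC_a)$, we denote by $v_a:\widetilde C_a\to V$ the simple parameterization of $C_a$. Their disjoint union $v:\widetilde C\to V$ is the *normalization* of $|C|$.

Let $E$ be the Hilbert space of real $2$-forms on $V$ of Sobolev class $L^2_6$. It embeds compactly in $\mathcal C^3$. Integration identifies $\mathcal Z$ with a subset of the Hilbert space $\mathcal H=\mathbf R\times E^*$, and we use the induced topology. An element of $\mathcal H^*$ is a pair $(\tau,\beta)\in\mathbf R\times E$, whose value at $(t,C)$ is $\tau t+\int_C\beta$.

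A smooth family of parameterized cycles defines a $\mathcal C^1$ map into $\mathcal H$. A subset of $\mathcal H$ has *dimension at most $m$* if it is covered by the images of countably many $\mathcal C^1$ maps from manifolds of dimension at most $m$. For $m<0$ this means that it is empty.

### 2.2. Compactness

The cycles in $\mathcal Z$ have bounded area. Hence the number of their components, the multiplicities and the homology classes of the components are bounded. By adjunction so are the genera, and therefore $n$ is bounded.

Let $x_k=(t_k,C_k)$ be a sequence with $t_k\to t\in I$, and let $u_k:\Sigma_k\to V$ be the normalization of $|C_k|$. By Gromov's theorem ([G], [Hu], [MS]), a subsequence is *Gromov convergent*. This means that there is a disjoint union $u:\Sigma\to V$ of nonconstant stable $J_t$-maps with the following properties.

i) There are maps $\pi_k:\Sigma_k\to\Sigma$ which collapse one circle to each node and are diffeomorphisms elsewhere. One has ${\rm dist}(u_k,u\circ\pi_k)\to0$ uniformly. Away from the nodes, the maps and the complex structures converge in $\mathcal C^\infty_{\rm loc}$.

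ii) Each collapsed circle lies in a conformal neck $[-R_k,R_k]\times S^1$, with $R_k\to\infty$, whose ends converge to the two punctured discs at the node. On the neck, $|du_k|=O(e^{-\kappa(R_k-|s|)})$ for a fixed $\kappa>0$ ([MS], 4.7). In particular no area is lost there.

iii) The multiplicities of $C_k$ are given by a fixed locally constant function $\mu$ on $\Sigma$.

Then $x_k$ converges in $\mathcal H$ to the cycle $x=(t,\sum m_aC_a)$ defined by $u$ and $\mu$. Thus $t:\mathcal Z\to I$ is proper.

We denote by $\Sigma^i$ the normalizations of the nonconstant irreducible components of $\Sigma$. On $\Sigma^i$ we have $u=v_{a(i)}\circ\varphi_i$, where $\varphi_i$ is a branched covering of degree $d_i$, and
$$m_a=\sum_{a(i)=a}\mu(\Sigma^i)\,d_i.$$

### 2.3. Decomposition according to $n$

**Proposition.** *i) Every $x\in\mathcal Z$ has a neighbourhood on which $n\ge n(x)$.*

*ii) If $x_k\to x$ is Gromov convergent and $n(x_k)=n(x)$, then $\Sigma$ is smooth.*

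*iii) $\mathcal Z_r^{\rm nod}$ is open in $\mathcal Z_r$. It is a smooth manifold of dimension $2r+1$, on which $t$ is a submersion.*

**Proof.** By (P) we have $n(C_a)\ge0$, with equality only for spheres with $c_1\cdot C_a=1$. For a Gromov convergent sequence,
$$n(x_k)\ \ge\ \sum_i\big(c_1\cdot u_*[\Sigma^i]+g(\Sigma^i)-1\big)\ \ge\ \sum_i d_i\,n(C_{a(i)})\ \ge\ n(x).$$
The first inequality holds because each connected component of $\Sigma$ contains some $\Sigma^i$, and has arithmetic genus at least the sum of the corresponding $g(\Sigma^i)$. The second is Riemann–Hurwitz. This proves i).

In case of equality, each connected component contains exactly one $\Sigma^i$, which carries all its genus. The rest consists of trees of constant spheres, which stability forbids. This proves ii). Moreover the $\varphi_i$ are unramified, and $\sum_{a(i)=a}d_i=1$ whenever $n(C_a)>0$. If $n(C_a)=0$, then $C_a$ is a sphere, so each corresponding $d_i$ equals $1$.

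Now let $x$ be nodal. We use automatic regularity [HLS]: the pairs $(t',C'_a)$ near an immersed curve $C_a$ with $c_1\cdot C_a>0$ form a manifold of dimension $2n(C_a)+1$ on which $t'$ is a submersion. A tangent vector is determined by $\dot t$ and by the normal part of the variation.

In particular, if $n(C_a)=0$ there is only one nearby curve for each $t'$. Since the components of $C_k$ are distinct, we get $\sum_{a(i)=a}d_i=1$ in this case too. So every sequence in $\mathcal Z_{n(x)}$ tending to $x$ converges smoothly, component by component. Hence $\mathcal Z_{n(x)}$ coincides near $x$ with the fibre product over $I$ of these manifolds, which proves iii). ∎

### 2.4. Limits of sections

Fix an exponent $2<p<\infty$.

**Lemma.** *Let $u_k\to u$ be as in 2.2, and let $L$ be a Hermitian line bundle with connection on $V$. Let $h_k$ be sections of $u_k^*L$ of class $L^p_1$, with $|h_k|=O(1)$ and $|\overline\partial h_k|=O(|du_k|)$.*

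*Then, along a subsequence, ${\rm dist}(h_k,h\circ\pi_k)\to0$ uniformly, where $h$ is a continuous section of $u^*L$ on $\Sigma$. This section is of class $L^p_1$ on each $\Sigma^i$, and constant on each constant component. In particular, if it vanishes on all the $\Sigma^i$, it vanishes identically.*

**Proof.** Away from the nodes, elliptic estimates give a subsequence converging weakly in $L^p_{1,\rm loc}$ and locally uniformly. The limit $h$ is bounded and satisfies $|\overline\partial h|=O(|du|)$. It therefore extends as an $L^p_1$ section to the normalization of each component. On a constant component it is a holomorphic function, hence a constant.

On a neck, with coordinate $\zeta=s+i\theta$, we trivialize $L$. Then $h_k$ is a function with $|\partial_{\bar\zeta}h_k|=O(e^{-\kappa(R_k-|s|)})$. The fundamental solution $\frac1{2\pi}\coth(\zeta/2)$ of $\partial_{\bar\zeta}$ on the cylinder is the sum of a bounded function and an integrable one. For $R\ge1$, convolve it with the restriction of $\partial_{\bar\zeta}h_k$ to $\{|s|\le R_k-R\}$. This gives a function $g_k=O(e^{-\kappa R})$ such that $h_k-g_k$ is holomorphic and bounded on that region.

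By its Laurent expansion, $h_k-g_k$ is within $O(e^{-R})$ of a constant on $\{|s|\le R_k-2R\}$. So the oscillation of $h_k$ there tends to $0$ as $R\to\infty$, uniformly in $k$. This gives both the continuity of $h$ at the node and the uniform convergence.

The last assertion holds because every connected component of $\Sigma$ contains a nonconstant component. ∎

## 3. The conormal space of a cycle

### 3.1. An operator on the canonical bundle

Let $K=\Lambda^{2,0}$ be the canonical bundle of $(V,J_t)$. We identify these bundles, smoothly in $t$, with a fixed Hermitian line bundle with connection.

Let $u:\Sigma\to V$ be $J_t$-holomorphic, with $\Sigma$ smooth. Since $\Lambda^{2,1}=\Lambda^{0,1}\otimes K$, the $(2,1)$-part of a real $3$-form $\Gamma$ defined along $u$ pulls back to a form $\Gamma_u\in\Omega^{0,1}(u^*K)$. For a vector field $\xi$ along $u$, we define a pairing with values in real $2$-forms on $\Sigma$ by
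$$\langle\vartheta\otimes\Omega,\xi\rangle=-2\,{\rm Re}\,(\vartheta\wedge u^*\iota_\xi\Omega),\qquad \vartheta\in\Lambda^{0,1}\Sigma,\quad\Omega\in K.$$
At an immersed point, this is a nondegenerate pairing with the normal space. A $(2,0)$-form restricts to zero on a complex line, so
$$\langle\Gamma_u,\xi\rangle=u^*\iota_\xi\Gamma.\tag{1}$$

Let $\Omega$ be a local frame of $K$ and let $\eta=h\Omega$. The $(2,1)$-part of $d(\eta+\bar\eta)$ is $(\overline\partial h+ha+\bar hb)\otimes\Omega$, where $a$ and $b$ are smooth $(0,1)$-forms on $V$. For a function $h$ on $\Sigma$, we set
$$D_u(h\Omega)=(\overline\partial h+h\,u^*a+\bar h\,u^*b)\otimes\Omega.$$
This defines a real-linear Cauchy–Riemann operator on $u^*K$, with the following properties.

- It differs from $\overline\partial$ by a term of order zero and size $O(|du|)$.
- It commutes with pull-back by branched coverings.
- For a section $\eta$ of $K$ on $V$, one has $D_u(\eta\circ u)=(d(\eta+\bar\eta))_u$.

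Suppose that $\Sigma$ is closed and connected and that $c_1\cdot u_*[\Sigma]>0$. Then $u^*K$ has negative degree, so $D_u$ *is injective* by the similarity principle. By Riemann–Roch, its cokernel has real dimension $2(c_1\cdot u_*[\Sigma]+g-1)$.

Let $\Pi_t\alpha=\frac12(\alpha-\alpha(J_t\cdot,J_t\cdot))$ be the anti-invariant part of a real $2$-form. For a section $\eta$ of $u^*K$, put
$$q_u(\eta)=u^*\Big(\frac{d\Pi_t}{dt}(\eta+\bar\eta)\Big).$$
This is a $2$-form on $\Sigma$, of size $O(|\eta|\,|du|^2)$.

Consider a family of $J_{t(s)}$-holomorphic immersions $u_s$, with derivative $(\dot t,\xi)$ at $u$. Differentiating the identity $u_s^*\Pi_{t(s)}(\eta+\bar\eta)=0$ gives
$$\langle D_u\eta,\xi\rangle+\dot t\,q_u(\eta)=-d\big(u^*\iota_\xi(\eta+\bar\eta)\big).\tag{2}$$
This holds for every section $\eta$ of $u^*K$, since locally $\eta$ extends to $V$. Being local, it remains true for $u\circ\varphi$ and $\xi\circ\varphi$, where $\varphi$ is a branched covering, and for any $L^p_1$ section on the covering.

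### 3.2. Definition and codimension

Let $x=(t,\sum m_aC_a)$. The *conormal space* $N_x\subset\mathcal H^*$ is the set of $(\tau,\beta)$ for which there are sections $\eta_a$ of $v_a^*K$ with
$$D_{v_a}\eta_a=(d\beta)_{v_a},\qquad \tau=\sum_am_a\int_{\widetilde C_a}q_{v_a}(\eta_a).$$
The $\eta_a$ are unique, and we call them the *potential* of $(\tau,\beta)$. If $\beta=0$ the potential vanishes, so
$$dt=(1,0)\notin N_x.\tag{3}$$
We denote by $T_x\subset\mathcal H$ the annihilator of $N_x$.

**Proposition.** *$N_x$ is closed and has codimension $2n(x)+1$. If $x$ is nodal, $T_x$ is the tangent space to $\mathcal Z^{\rm nod}_{n(x)}$.*

**Proof.** Let $\xi$ be a normal field on the smooth part of $|C|$. Suppose that $\int_C\iota_\xi d\beta=0$ for all smooth $\beta$ vanishing near the singular points. Then $\xi=0$. Indeed, take $\beta=\phi\,\omega$ with $\phi=0$ on $|C|$. The integrand becomes $d\phi(\xi)\,\omega$, and the normal derivative of $\phi$ is arbitrary.

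A functional annihilating the image of $\bigoplus D_{v_a}$ has a smooth density, which on the smooth part has the form $\langle\cdot,\xi\rangle$. By (1) and the preceding remark, $\beta\mapsto(d\beta)_v$ maps $E$ onto $\bigoplus{\rm coker}\,D_{v_a}$. The kernel of this map has codimension $2n(x)$, and $N_x$ is the graph of a continuous linear function on it. This proves the first assertion.

If $x$ is nodal, the same remark shows that the tangent space to $\mathcal Z^{\rm nod}_{n(x)}$ injects into $\mathcal H$. On a tangent vector $(\dot t,\xi)$, the covector $(\tau,\beta)$ takes the value $\tau\dot t+\int_C\iota_\xi d\beta$. By (1) and (2), this vanishes when $(\tau,\beta)\in N_x$. So the tangent space is contained in $T_x$, and the dimensions agree. ∎

### 3.3. Uniform estimate and passage to the limit

**Proposition.** *Let $x_k\to x$ be Gromov convergent.*

*i) Let $\eta_k$ be sections of $u_k^*K$ with $|D_{u_k}\eta_k|=O(|du_k|)$. Then $|\eta_k|=O(1)$, so that Lemma 2.4 applies to them.*

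*ii) If $\ell_k\in N_{x_k}$ and $\ell_k\to\ell$, then $\ell\in N_x$. Moreover, the pull-backs of the potential of $\ell$ to the $\Sigma^i$ extend to a continuous section of $u^*K$ on $\Sigma$, which is constant on the constant components.*

**Proof.** i) Suppose that $M_k=\sup|\eta_k|\to\infty$ along a subsequence. By Lemma 2.4, we may assume that $\eta_k/M_k$ converges uniformly to a section $\eta$ with $\sup|\eta|=1$. On each $\Sigma^i$ we have $D_u\eta=0$, and $u^*K$ has degree $-d_i\,c_1\cdot C_{a(i)}<0$. So $\eta$ vanishes on each $\Sigma^i$, hence everywhere. This is a contradiction.

ii) Write $\ell=(\tau,\beta)$. By i), a subsequence of the potentials of the $\ell_k$ converges uniformly to a section $\eta$. It satisfies $D_u\eta=(d\beta)_u$ on each $\Sigma^i$. Since no area is lost in the necks, $\tau=\int_\Sigma\mu\,q_u(\eta)$.

Average $\eta|_{\Sigma^i}$ over the fibres of $\varphi_i$. With $a=a(i)$, this gives a bounded solution of $D_{v_a}\eta_a=(d\beta)_{v_a}$ outside the branch values, hence a solution on all of $\widetilde C_a$. By injectivity on $\widetilde C_a$, it does not depend on $i$. By injectivity on $\Sigma^i$, we have $\eta|_{\Sigma^i}=\varphi_i^*\eta_a$. Therefore $\tau=\sum m_a\int q_{v_a}(\eta_a)$. ∎

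## 4. Barriers

A *barrier* at $x\in\mathcal Z$ is a $\mathcal C^1$ function $G$ on a neighbourhood of $x$ in $\mathcal H$, nonnegative on $\mathcal Z$, with the following two properties.

**(B1)** If $y\in\mathcal Z$ is close to $x$ and $G(y)>0$, then $n(y)>n(x)$.

**(B2)** Let $y_k\to x$ in $\mathcal Z$ with $G(y_k)>0$, let $\ell_k\to\ell$ in $\mathcal H^*$, and let $\lambda_k\in\mathbf R$. If $\ell_k+\lambda_k\,dG(y_k)\in N_{y_k}$ for all $k$, then $\ell\in N_x$.

No bound is assumed on the $\lambda_k$.

### 4.1. A barrier at a nodal cycle

**Proposition.** *Let $x=(t,C)$ be nodal, with arbitrary multiplicities, and let $r=n(x)$. There is a barrier at $x$ whose zero set in $\mathcal Z$ coincides near $x$ with $\mathcal Z_r$.*

**Proof.** *1) Construction of $G$.* By the proof of Proposition 3.2, there are smooth forms $\beta_1,\dots,\beta_{2r}$, vanishing near the nodes of $|C|$, such that the linear map
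$$\Phi(t',C')=\Big(t',\int_{C'}\beta_1,\dots,\int_{C'}\beta_{2r}\Big)$$
restricts to a chart of $\mathcal Z_r$ near $x$. Let $(s_0,C(s))$ be the element of $\mathcal Z_r$ with coordinates $s=(s_0,\dots,s_{2r})$.

We need an equation for $|C(s)|$. Take the normal bundle of its normalization, for a Hermitian metric of $J_{s_0}$. The exponential map immerses a small disc bundle in $V$, and two sheets overlap only near the nodes. On each sheet, the pull-back of the normal bundle has a tautological section, which trivializes it off the zero section. Taking the tensor product over the sheets gives a complex line bundle on $V$, with a section $\sigma_s$ whose zero set is $|C(s)|$.

This construction is smooth in $s$. Since $s$ varies in a ball, we may regard all the $\sigma_s$ as sections of one Hermitian line bundle $L$ with connection. We write $\sigma$ for the section corresponding to $x$.

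In a local frame, $\sigma_s$ is a nonvanishing function times a product of at most two fibre coordinates. The differential of a fibre coordinate $w$ is complex-linear along $\{w=0\}$, so $\overline\partial w=O(|w|)$. Hence, uniformly in $s$,
$$|\overline\partial_{J_{s_0}}\sigma_s|=O(|\sigma_s|).\tag{4}$$

For $y=(t',C')\in\mathcal H$ near $x$, we define
$$G(y)=\int_{C'}|\sigma_{\Phi(y)}|^2\,\omega,$$
where the integral denotes the pairing of $E^*$ with $E$. This function is smooth, nonnegative on $\mathcal Z$, and zero on $\mathcal Z_r$. Conversely, if $y\in\mathcal Z$ and $G(y)=0$, then $|C'|\subset|C(\Phi(y))|$. This gives $n(y)\le r$, so $y\in\mathcal Z_r$ by 2.3. We have proved the assertion on the zero set, and (B1) follows.

*2) Passage to the limit.* Let $y_k=(t_k,C_k)$, $\ell_k$ and $\lambda_k$ be as in (B2), and write $\ell=(\tau,\beta)$. We pass freely to subsequences, and assume that $(y_k)$ is Gromov convergent. Put
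$$s^k=\Phi(y_k),\qquad \delta_k=\max_{|C_k|}|\sigma_{s^k}|.$$
Then $\delta_k>0$ and $\delta_k\to0$. By (4) and Lemma 2.4, the sections $h_k=\delta_k^{-1}\sigma_{s^k}\circ u_k$ converge uniformly to a section $h$ with $\sup|h|=1$. By the last assertion of that lemma,
$$\int_\Sigma\mu\,|h|^2\,u^*\omega>0.\tag{5}$$

The differential of $G$ is
$$dG(y_k)=(0,|\sigma_{s^k}|^2\omega)+\sum_{j=0}^{2r}\Big(\int_{C_k}\partial_{s_j}|\sigma_s|^2\big|_{s=s^k}\,\omega\Big)\Phi_j,$$
where $\Phi_0=(1,0)$ and $\Phi_j=(0,\beta_j)$ for $j\ge1$. After division by $\delta_k$, the coefficients of the $\Phi_j$ converge to
$$e_j=\int_\Sigma\mu\;2\,{\rm Re}\,(\partial_{s_j}\sigma,h)\,u^*\omega.$$
Along $u_k$, the covectors $\delta_k^{-1}d|\sigma_{s^k}|^2$ converge uniformly to
$$\Theta=2\,{\rm Re}\,(\nabla\sigma,h).$$
This is a continuous section of $u^*T^*V$, and it vanishes on the image of $du$.

Rescale the given relation to $a_k\ell_k+b_k\delta_k^{-1}dG(y_k)\in N_{y_k}$, with $a_k^2+b_k^2=1$ and $(a_k,b_k)\to(a,b)$. By Proposition 3.3 i), the potentials converge uniformly to a section $\eta$, continuous on $\Sigma$ and constant on the constant components. It satisfies
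$$D_u\eta=\Gamma_u,\qquad \Gamma=a\,d\beta+b\Big(\Theta\wedge\omega+\sum_{j\ge1}e_j\,d\beta_j\Big),\qquad \int_\Sigma\mu\,q_u(\eta)=a\tau+be_0.\tag{6}$$
We shall test (6) against two kinds of vector fields.

*3) Testing against a tangent vector.* Let $X=(\dot t,\xi)\in T_x$ and $\dot s=\Phi(X)$. Pull $\xi$ back to the $\Sigma^i$ and integrate (2) with weight $\mu$. Using (1) and (6), we get
$$a\,\ell(X)+b\Big(\int_\Sigma\mu\,\Theta(\xi)\,u^*\omega+\sum_{j\ge0}e_j\dot s_j\Big)=0.$$
Since $\sigma_s$ vanishes on $|C(s)|$, we have $\nabla_\xi\sigma+\sum\dot s_j\partial_{s_j}\sigma=0$ along $|C|$. So the bracket vanishes, and $a\,\ell(X)=0$ for all $X\in T_x$. It remains to prove that $a\ne0$.

*4) The secant field.* Let $P\subset\coprod\Sigma^i$ be the finite set consisting of the ramification points of the $\varphi_i$, the points over nodes of $\Sigma$, and the points mapped to nodes of $|C|$. Outside $P$, we now denote by $\xi$ the normal field defined by
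$$\nabla_\xi\sigma=h.$$

Outside small balls around the nodes of $|C|$, write $u_k=\exp_{\bar u_k}\nu_k$. Here $\bar u_k$ takes its values in $|C(s^k)|$, and $\nu_k$ is normal to this curve. Then $\nu_k=O(\delta_k)$ and $\nu_k/\delta_k\to\xi$ uniformly.

Let $\gamma_k\to\gamma$ in $\mathcal C^1$ be $2$-forms supported outside these balls. Apply Stokes' formula to the homotopy $\exp_{\bar u_k}(\varrho\,\nu_k)$, $0\le\varrho\le1$. The integrand is $O(\delta_k|du_k|^2)$, so the necks contribute nothing in the limit, and
$$\frac1{\delta_k}\int\mu\,(u_k^*\gamma_k-\bar u_k^*\gamma_k)\longrightarrow\int\mu\,u^*\iota_\xi d\gamma.\tag{7}$$
The same formula holds on a single disc $\Delta\subset\Sigma^i\setminus P$ embedded by $u$, provided the supports avoid a fixed neighbourhood of $u(\partial\Delta)$.

First take $\gamma_k=\beta_j$. Since $C_k\to C$, for large $k$ the map $\bar u_k$ has weighted degree $m_a$ over the $a$-th component of $C(s^k)$. The left side of (7) is then $\delta_k^{-1}(\int_{C_k}\beta_j-\int_{C(s^k)}\beta_j)$, which is zero by the definition of $s^k$. Hence
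$$\int_\Sigma\mu\,u^*\iota_\xi d\beta_j=0\qquad(j\ge1).\tag{8}$$

Next work on a disc $\Delta$, and take $\gamma_k=\Pi_{t_k}(\eta'+\bar\eta')$, where $\eta'$ is a section of $K$ with small support. The left side of (7) vanishes, because $C_k$ and $C(s^k)$ are both $J_{t_k}$-holomorphic. By a partition of unity and density,
$$\int_{\Sigma^i}\langle D_u\eta',\xi\rangle=0\tag{9}$$
for every $L^p_1$ section $\eta'$ of $u^*K$ with compact support in $\Sigma^i\setminus P$.

*5) The residues cancel.* We claim that the section $\eta$ of (6) satisfies
$$\int_\Sigma\mu\,\langle D_u\eta,\xi\rangle=0.\tag{10}$$

We first show that at each point of $P$, in a local coordinate $\zeta$, one has
$$u^*\iota_\xi\eta=({\rm Res}+o(1))\,d\zeta/\zeta$$
for some number ${\rm Res}\in\mathbf C$. Over a smooth point of $|C|$ the field $\xi$ is bounded, so ${\rm Res}=0$.

Near a node $p$ of $|C|$, we have $\sigma=zw$ in a suitable frame. Here $(z,w)$ are smooth complex-valued coordinates whose differentials at $p$ are complex-linear. Let $Z\subset\Sigma$ be a connected component of $u^{-1}(p)$. Both sections are constant on $Z$, say $h=h_Z$ and $\eta=\eta_Z\,dz\wedge dw$.

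Consider a point of $P$ in $Z$ at which $u$ covers the branch $\{w=0\}$ with local degree $e$. There $dw(\xi)=h/z$, and $dz/z$ pulls back to $(e+o(1))\,d\zeta/\zeta$. So ${\rm Res}=-e\,\eta_Zh_Z$. On the branch $\{z=0\}$ we get ${\rm Res}=+e\,\eta_Zh_Z$ in the same way. The sum of the residues at $Z$ is therefore
$$(e''-e')\,\eta_Zh_Z,$$
where $e'$ and $e''$ are the sums of the local degrees over $\{w=0\}$ and $\{z=0\}$ respectively.

This sum is zero. Indeed, suppose that $h_Z\neq0$. Take a small neighbourhood of $Z$ bounded by circles around the points just considered, and let $Z_k\subset\Sigma_k$ be its preimage by $\pi_k$. Write $\sigma_{s^k}=z_kw_k$, where $(z_k,w_k)\to(z,w)$. On $Z_k$, the function $(z_kw_k)\circ u_k/\delta_k$ is uniformly close to $h_Z$. So it has no zero, and its winding number on each boundary circle is zero. Consequently $z_k\circ u_k$ has no zero on $Z_k$, and its total winding number on $\partial Z_k$ is $e'-e''$. Thus $e'=e''$.

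Now apply (9) to $\chi_\epsilon\eta$, where $\chi_\epsilon$ is a radial cutoff at scale $|\zeta|\sim\epsilon$ which vanishes near $P$. The form $\langle D_u\eta,\xi\rangle$ is $O(|du|^2|\xi|)=O(|\zeta|^{-1})$, hence integrable. Letting $\epsilon\to0$, we get
$$\int_{\Sigma^i}\langle D_u\eta,\xi\rangle=\lim_{\epsilon\to0}\,2\,{\rm Re}\int d\chi_\epsilon\wedge u^*\iota_\xi\eta=\sum_{P\cap\Sigma^i}2\,{\rm Re}\,(2\pi\sqrt{-1}\;{\rm Res}).$$
Since $\mu$ is constant on each $Z$, summing over $i$ proves (10).

*6) Conclusion.* Suppose that $a=0$, so that $b=\pm1$. We have $\Theta(\xi)=2|h|^2$. By (1), (6) and (8), the left side of (10) equals $2b\int\mu\,|h|^2u^*\omega$. This contradicts (5). Hence $a\ne0$, and step 3 shows that $\ell$ annihilates $T_x$. So $\ell\in N_x$. ∎

### 4.2. A barrier at a holomorphic crossing

**Proposition.** *Let $x=(t,C)$ have a holomorphic crossing.*

*i) So does every element of $\mathcal Z_{n(x)}$ close to $x$.*

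*ii) Suppose that $x\in\overline{\mathcal S}$ and that the members of $\mathcal S$ have embedded support. Then there is a barrier at $x$ which is positive at points of $\mathcal S$ arbitrarily close to $x$.*

**Proof.** Choose holomorphic coordinates $(z,w)$ centred at the crossing point $p$, and let $U_\rho$ be the ball of radius $\rho$. After rescaling, we may assume that $J_{t'}$ is standard near $\overline U_3$ for $t'$ close to $t$. We may also assume that $|C|\cap\overline U_3$ is the union of the branches $B_1,B_2,\dots$, and that these meet only at $p$. Let $p_j\in\widetilde C$ be the point of $B_j$ over $p$.

Let $\chi$ be a cutoff function, equal to $1$ on $U_1$ and supported in $U_2$. Let $c$ be a smooth function equal to $j$ near $B_j\cap{\rm supp}\,d\chi$. Set
$$\gamma=c\,d\chi\wedge z\,dw,\qquad\psi(t',C')=\int_{C'}\gamma,\qquad G=|\psi|^2.$$
For $\lambda\in\mathbf C$, let $\ell^\lambda=(0,2\,{\rm Re}(\lambda\gamma))\in\mathcal H^*$. Every real multiple of $dG(y)$ has this form.

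The covector $\ell^\lambda$ belongs to $N_x$. Its potential is $-j\lambda\chi\,dz\wedge dw$ on $B_j$ and zero elsewhere. Indeed this section solves the required equation, and $q$ vanishes on it because the path is constant on $U_3$. If $\lambda\ne0$, the potential takes distinct values at the points $p_j$.

We call a Gromov convergent sequence $y_k=(t_k,C_k)\to x$ *linked* if some connected component of $u^{-1}(p)$ contains points lying over two different $p_j$. Proposition 3.3 ii) gives at once:

(a) *If $(y_k)$ is linked, no $\ell^\lambda$ with $\lambda\ne0$ is a limit of elements of $N_{y_k}$.*

On the other hand:

(b) *If $(y_k)$ is not linked, then for large $k$ we have $\psi(y_k)=0$, and $y_k$ has a holomorphic crossing.*

To prove (b), note that $u^{-1}(\overline U_3)$ is then a disjoint union of closed sets $F_j$, with $u(F_j)=B_j$. So for large $k$, the set $u_k^{-1}(U_{5/2})$ is a disjoint union of open sets $F_{k,j}$, each mapped properly into $U_{5/2}$ and close to $B_j$. The contribution of $F_{k,j}$ to $\psi(y_k)$ is
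$$j\int_{F_{k,j}}\mu\,u_k^*\big(d(\chi\,z\,dw)-\chi\,dz\wedge dw\big)=0.$$
Also, the holomorphic curves $u_k(F_{k,1})$ and $u_k(F_{k,2})$ converge to positive multiples of $B_1$ and $B_2$, so they intersect. Since $u_k$ is the normalization of $|C_k|$, an intersection point has at least two branches. This proves (b).

By Proposition 2.3 ii), a sequence in $\mathcal Z_{n(x)}$ is not linked. So (b) gives i) and (B1).

For (B2), we may assume that the sequence is Gromov convergent. It is linked, by (b). The hypothesis reads $\ell_k+\ell^{\lambda'_k}\in N_{y_k}$, with $\lambda'_k\in\mathbf C$. If the $\lambda'_k$ were unbounded, dividing by $|\lambda'_k|$ would contradict (a). So a subsequence converges to some $\lambda'$, and $\ell+\ell^{\lambda'}\in N_x$ by 3.3. Hence $\ell\in N_x$.

Finally, take a Gromov convergent sequence $z_k\to x$ in $\mathcal S$. It is linked, by (b). If $\psi$ vanished on $\mathcal S$ near $x$, then $\ell^1$ would belong to $N_{z_k}$ for large $k$, by Proposition 3.2. This contradicts (a). ∎

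## 5. Proof of Theorem 1

Let $Y$ be the closure of $\mathcal S$ in $\mathcal Z$.

### 5.1. Local minima on $Y$

**Proposition.** *Let $F$ be a $\mathcal C^1$ function on a neighbourhood in $\mathcal H$ of a point $x\in Y$. If $F|_Y$ has a local minimum at $x$, then $dF(x)\in N_x$.*

**Proof.** Since $n$ is bounded, we can argue by descending induction on $r=n(x)$. So we assume the result, for all functions, at all points of $Y$ where $n>r$.

Add $\|y-x\|^2$ to $F$, which does not change $dF(x)$. We can then choose a closed ball $U$ centred at $x$ such that:

- $\mathcal Z\cap U$ is compact, and $n\ge r$ on it;
- $x$ is the only minimum point of $F$ on $Y\cap U$.

It follows that any sequence in $Y\cap U$ along which $F$ tends to $F(x)$ converges to $x$.

*1) The case $x\in\mathcal S$.* Here $dF(x)$ annihilates the tangent space to $\mathcal S$, which is $T_x$ by 3.2.

*2) The case $x\notin\mathcal S\cup\mathcal B$.* There are a barrier $G$ at $x$ and points $z_k\in\mathcal S$ tending to $x$ with $G(z_k)>0$. If $x$ is not nodal, this is Proposition 4.2. If $x$ is nodal, it follows from Proposition 4.1, because a connected neighbourhood of $x$ in $\mathcal Z_r^{\rm nod}$ does not meet $\mathcal S$.

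Put $\epsilon_k=G(z_k)/k$. The function $F+\epsilon_k/G$ attains its minimum on $Y\cap U\cap\{G>0\}$ at some point $y_k$. Since $F(y_k)\le F(z_k)+1/k$, we have $y_k\to x$. For large $k$, the point $y_k$ is interior to $U$, and $n(y_k)>r$ by (B1). The induction hypothesis gives
$$dF(y_k)-\epsilon_k\,G(y_k)^{-2}\,dG(y_k)\in N_{y_k}.$$
By (B2), $dF(x)\in N_x$.

*3) The case $x\in\mathcal B$.* The set $Q=\mathcal B\cap\mathcal Z_r\cap U$ is compact, by 2.3 and 4.2 i). By the induction hypothesis and the first two cases, the proposition holds at every point of $(Y\cap U)\setminus Q$.

Let $X\in T_x$ be nonzero. Since $\dim T_x=2r+1$, there is a continuous linear map $\Psi:\mathcal H\to\mathbf R^{2r}$ whose restriction to $T_x$ is onto, with kernel $\mathbf RX$. In particular,
$$\lambda\circ\Psi\notin N_x\quad\text{for every nonzero }\lambda\in(\mathbf R^{2r})^*.\tag{11}$$

Near $x$, the restriction of $\Psi$ to $\mathcal S$ is a submersion. Otherwise there would be points $z_k\to x$ in $\mathcal S$ and unit covectors $\lambda_k$ with $\lambda_k\circ\Psi\in N_{z_k}$. By 3.3, this contradicts (11).

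On the other hand, (G) implies that the compact set $\Psi(Q)$ has measure zero. We can therefore find $z_k\in\mathcal S$ with $z_k\to x$ and $\Psi(z_k)\notin\Psi(Q)$. Choose $M_k>0$ so large that
$$M_k\,{\rm dist}(\Psi(z_k),\Psi(Q))^2>F(z_k)-F(x).$$
Let $y_k$ minimize $F+M_k|\Psi-\Psi(z_k)|^2$ on $Y\cap U$. Comparison with $z_k$ shows that $y_k\notin Q$ and that $F(y_k)\le F(z_k)$. Hence $y_k\to x$, and for large $k$
$$dF(y_k)+\lambda_k\circ\Psi\in N_{y_k}$$
for some $\lambda_k\in(\mathbf R^{2r})^*$.

The $\lambda_k$ are bounded. Otherwise, dividing by $|\lambda_k|$ and applying 3.3 would contradict (11). Passing to a limit, we get $dF(x)+\lambda\circ\Psi\in N_x$ for some $\lambda$. Evaluating on $X$ gives $dF(x)(X)=0$. Since $X$ was arbitrary, $dF(x)\in N_x$. ∎

### 5.2. End of the proof

The set $t(\mathcal S)$ is a nonempty interval. Suppose that one of its endpoints $t_*$ belongs to $I$. By properness, there is a point $x\in Y$ with $t(x)=t_*$. Then $t$ or $-t$ has a minimum on $Y$ at $x$. By 5.1 we get $dt\in N_x$, which contradicts (3). Hence $t(\mathcal S)=I$. ∎

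## 6. Isotopy of symplectic surfaces

### 6.1. Generic paths

We use the following standard transversality statement. Manifolds of negative dimension are empty.

**Proposition.** *Let $\mathcal O\subset I\times V$ be open, with slices $\mathcal O_t\subset V$. Every smooth path of tame structures has arbitrarily $\mathcal C^\infty$-small perturbations, unchanged outside $\mathcal O$, with the following property.*

*Consider the tuples $(t,C_1,\dots,C_m)$ of distinct irreducible $J_t$-curves with given classes and genera, each meeting $\mathcal O_t$. Let $r=\sum n(C_a)$. These tuples form a smooth manifold of dimension $2r+1$. Those which are not nodal lie in the images of smooth manifolds of dimension $2r-1$.*

This is the Sard–Smale theorem, combined with the fact that evaluation of holomorphic $1$-jets at distinct marked points is a submersion on the universal moduli space. That fact only requires varying $J$ near one injective point of each component. See [MS], Chapter 3, and for jets [Sh1], [OZ], [Z] and [We], Appendix A. After allowing the marked points to move, a critical point, a tangency and a triple point have real codimensions $4-2$, $6-4$ and $8-6$ respectively.

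### 6.2. The integrable structure

Let $(V,J_0)$ be a del Pezzo surface. We first assume:

(∗) *every irreducible curve with $c_1\cdot C=1$ is immersed.*

By adjunction and the Hodge index theorem, such a curve is either an exceptional curve, or an anticanonical curve on a surface of degree $1$. So (∗) holds in degree at least $2$. In degree $1$ it holds for a general choice of the eight blown-up points, since a general pencil of cubics has no cuspidal member.

**Lemma.** *i) In $\mathbf{CP}^2$, the cycles of class $A$ with $n=r$ which are not nodal form a set of real dimension at most $2r-2$.*

*ii) Under (∗), there is a very ample curve $H\subset V$ with the following property. For every $r$, the cycles of class $A$ with $n=r$ which are not nodal, and have no point with two branches outside $H$, form a set of real dimension at most $2r-2$.*

**Proof.** i) This is Zariski's theorem, applied to the supports ([CH], Propositions 2.1 and 2.2). It states that the reduced, possibly reducible, plane curves of degree $d$ and geometric genus $g$ form a variety of pure dimension $3d+g-1$, whose general members are nodal. Here $g-1=\sum(g_a-1)$.

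ii) The cycles of class $A$ form the projective space $|A|$. Partition it into finitely many smooth irreducible locally closed subvarieties $W$. We can arrange that over each $W$ the multiplicities are constant, and the supports form an equisingular family with a simultaneous normalization.

A tangent vector to $W$ gives a normal variation $\xi$. Through $\Omega\mapsto v_a^*\iota_\xi\Omega$, it defines an element of
$$\bigoplus_aH^0(\widetilde C_a,M_a),\qquad M_a=K_{\widetilde C_a}\otimes v_a^*K^{-1}.$$
At a general point of $W$ this map is injective, since a local vector field in its kernel would move no component (cf. [CH], 2.2). We have $\deg M_a=2g_a-2+c_1\cdot C_a>2g_a-2$, so the target has complex dimension $r$. Hence $\dim_{\mathbf C}W\le r$.

Suppose that equality holds, so that the map is onto. A zero of $dv_a$ is then a base point of $M_a$. This is impossible if $c_1\cdot C_a\ge2$, and $dv_a$ has no zero if $c_1\cdot C_a=1$, by (∗). So the members of $W$ are immersed. If they are not nodal, each of them has a point with at least two branches.

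For each such $W$, choose one member and one such point on it. Take $H$ avoiding these finitely many points. The members of $W$ with no two-branch point outside $H$ then lie in a proper subvariety of $W$. ∎

### 6.3. Proof of Theorems 2 and 3

Let $S$ be a surface as in one of the two theorems, and let $A$ be its class. Assume (∗) for the moment.

*1) A structure adapted to $S$.* There is a tame structure $J_1$ for which $S$ is holomorphic. This is classical except perhaps at a node, where we argue as follows. In suitable symplectic bases of the two tangent planes,
$$\omega=e^{12}+e^{34}+a\,e^{13}+b\,e^{24},$$
and positivity of the node means $ab<1$. By rescaling the bases, we can arrange that either $|a|,|b|<1$ or $a=-b$. In both cases the product complex structure is tame. We take it constant in a chart where the two branches are coordinate planes, and extend it along $S$ and then to $V$.

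*2) The path.* Let $H$ be given by Lemma 6.2. Choose a metric on $V$ of diameter less than $1/2$, and set
$$I=(-1,2),\qquad\mathcal O=\{(t,p)\in I\times V\mid{\rm dist}(p,H)<|t|\}.$$
Take a path of tame structures equal to $J_0$ for $t\le1/2$ and to $J_1$ at $t=1$. Perturb it as in 6.1. By automatic regularity, after a small symplectic isotopy $S$ is still holomorphic for the structure at $t=1$.

For $t\ne0$, every $J_t$-curve meets $\mathcal O_t$. This is clear if $|t|\ge1/2$. If $|t|<1/2$, a curve missing $\mathcal O_t$ would be a $J_0$-curve disjoint from the ample curve $H$. So Proposition 6.1 applies to all curves with $t\ne0$. Note also that the path equals $J_0$ near $(0,p)$, for every $p\notin H$.

*3) Condition (P).* At $t=0$ it holds because $-K$ is ample. For $t\neq0$, an irreducible curve satisfies $2n(C)+1\ge0$, that is, $c_1\cdot C\ge1-g$. Suppose that $c_1\cdot C\le0$. Then $g\ge1$, and adjunction gives $C\cdot C\ge g-1\ge0$.

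Now $b^+(V)=1$ and $c_1^2>0$. Both $c_1$ and $[C]$ pair positively with $[\omega]$, since a multiple of $c_1$ is represented by a $J_0$-curve. So $c_1$ lies in the open forward cone of the intersection form, and $[C]$ is a nonzero element of its closure. This forces $c_1\cdot C>0$, a contradiction.

*4) Condition (G).* Let $\mathcal S$ be the component containing $(1,S)$. Over $t\ne0$, condition (G) follows from 6.1. Over $t=0$, it follows from Lemma 6.2 i) in the case of $\mathbf{CP}^2$. In the case of Theorem 3 the members of $\mathcal S$ are embedded, and a point with two branches outside $H$ is a holomorphic crossing. So (G) follows from Lemma 6.2 ii).

*5) The isotopy.* By Theorem 1, $\mathcal S$ contains a point with $t=0$. A smooth path in the connected manifold $\mathcal S$, from $(1,S)$ to this point, is a symplectic isotopy from $S$ to a complex curve. The smooth members of $|A|$ form a connected set, so any two embedded surfaces in the class $A$ are isotopic. This proves Theorem 2, and Theorem 3 under (∗). The argument applies equally to disconnected embedded surfaces with $c_1>0$ on each component.

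*6) Removing (∗).* Let $(V,J_0)$ be any del Pezzo surface of degree $1$. A small deformation $J_0'$ satisfies (∗) and is still tamed by $\omega$. This gives the uniqueness statement, which does not involve the complex structure.

It remains to find one smooth $J_0$-curve in the class $A$. Since $A$ contains an irreducible $J_0'$-curve, it is an exceptional class or a nef class. These notions are the same for $J_0$ and $J_0'$. Exceptional classes and the class $-K$ have smooth members. Any other nonzero nef class has $c_1\cdot A\ge2$, and is therefore base-point free ([Hb], Theorem III.1). It then has a smooth member by Bertini's theorem. ∎

**Comments.** Some positivity of $c_1$ is needed in Theorem 3. R. Fintushel and R. Stern [FS] constructed infinitely many non-isotopic homologous symplectic tori in classes with $c_1\cdot A=0$.

We have not treated classes with $c_1\cdot A>0$ in other rational or ruled manifolds. There a limit cycle can have components with $c_1\le0$, and the proof of Proposition 3.3 breaks down. Nor do we claim that $\mathcal Z$ is locally Euclidean near an arbitrary cycle.
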